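\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\epsilon}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\Lie}{\mathcal L}
\newcommand{\Neg}{\mathcal N}
\newcommand{\Hil}{\mathcal H}
\newcommand{\tZ}{\widetilde Z}
\newcommand{\gS}{g_{\mathbb S}}
\newcommand{\stepheader}[1]{\medskip\noindent\textbf{#1}.}

\title[Stationary vacuum horizons]
{Stationary vacuum horizons with prescribed topology up to a highly connected factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

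\begin{document}

\begin{abstract}
For every closed stably parallelizable manifold \(X\) of positive dimension we construct asymptotically flat stationary vacuum black holes, in all sufficiently high dimensions, whose horizon is the product of \(X\) with an arbitrarily highly connected manifold. In particular, every finitely presented group is the fundamental group of such a horizon.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A black hole in equilibrium is modelled by a stationary solution of the vacuum Einstein equations which approaches Minkowski space at infinity. In four spacetime dimensions its horizon is spherical. In higher dimensions many other topologies are known to occur for apparent horizons in initial data. But initial data only have to satisfy the underdetermined constraint equations, whereas the stationary equations are a determined system with no freely prescribable functions. We ask whether the topological variety survives in equilibrium: How complicated can the horizon of a stationary vacuum black hole be? Our answer is that, if the dimension may be large, there is no restriction on the homotopy type in any fixed range of degrees beyond that imposed by compactness.

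\subsection*{Stationary vacuum black holes}

Let \(\Omega\) be the interior of a connected \(n\)-manifold with compact boundary \(\Sigma\) and with one end, diffeomorphic to the complement of a ball in \(\R^n\). By a \emph{stationary vacuum black hole with horizon \(\Sigma\)} we mean a smooth Ricci flat Lorentzian metric \(\mathbf g\) on \(\R\times\Omega\) with the following properties.
\begin{itemize}
\item[(a)] The slices \(\{t\}\times\Omega\) are spacelike Cauchy hypersurfaces.
\item[(b)] In suitable coordinates on the end, \(\mathbf g=-dt^2+|dx|^2+O(|x|^{2-n})\), with corresponding decay of derivatives, and \(\partial_t\) extends to a complete Killing field.
\item[(c)] Every point lies in the past and in the future of the end.
\item[(d)] The metric extends smoothly across a bifurcate Killing horizon which bounds \(\R\times\Omega\) and has bifurcation surface \(\Sigma\).
\end{itemize}

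The main known restriction is that horizons admit metrics of positive scalar curvature. This is due to Hawking \cite{Hawking} for \(n=3\), and to Galloway and Schoen \cite{GS}, \cite{Galloway} in general. An analytic rotating black hole also has a rotational symmetry \cite{HIW}, which gives further restrictions when \(n=4\) \cite{HHI}.

Examples are scarce. The Myers--Perry black holes \cite{MP} have spherical horizons. For \(n=4\) there are also the black ring of Emparan and Reall \cite{ER}, with horizon \(S^1\times S^2\), and combinations such as the black Saturn \cite{EF}. For \(n\geq5\) we know of no published existence proof for a horizon other than the sphere. The blackfold method of Emparan, Harmark, Niarchos and Obers \cite{EHNO}, \cite{EHNOR}, \cite{CE} predicts products of spheres by a formal expansion, and some of these have been found numerically \cite{KKR}. Armas and Blau \cite{AB} relate the method to minimal surfaces. Further topologies are known for near-horizon geometries \cite{KL} and in the presence of matter \cite{KR}.

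For initial data the situation is very different. Following work of Schwartz \cite{Schwartz}, Dahl and Larsson \cite{DL} proved that the unit normal bundle of any closed submanifold of \(\R^n\) of codimension at least three is an outermost apparent horizon. They deduced that apparent horizons can have any finitely presented fundamental group. The present paper gives a stationary counterpart of their theorem.

\subsection*{Statement of results}

Our main result realizes a given manifold as a factor of the horizon.

\begin{thm}\label{thm:main}
Let \(X\) be a closed stably parallelizable manifold of positive dimension, and let \(l\geq1\). There is an \(l\)-connected closed manifold \(Y\), which is a product of spheres and Stiefel manifolds, such that for all sufficiently large \(p\) there is a stationary vacuum black hole with horizon diffeomorphic to
\[
X\times Y\times S^p .
\]
If \(l\leq5\), then \(Y\) can be chosen to be a product of spheres.
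\end{thm}

In these black holes \(\Omega\) is the exterior of a compact domain in \(\R^n\). Within this class the hypothesis on \(X\) is necessary, since every factor of a closed hypersurface in \(\R^n\) is stably parallelizable. Some additional factor is necessary as well, since \(X\) need not admit positive scalar curvature. The dimension we need depends on \(X\), and we do not classify the horizons in a fixed dimension.

Theorem \ref{thm:main} gives the following examples.
\begin{itemize}
\item
Every finitely presented group is the fundamental group of a connected stationary vacuum horizon, in all sufficiently high dimensions. To see this, take for \(X\) the boundary of a regular neighborhood in \(\R^5\) of a finite \(2\)-complex with that fundamental group.
\item
For every finite complex \(P\) and every \(l\) there is a stationary vacuum horizon with an \(l\)-connected map to \(P\). Here \(X\) is the boundary of a regular neighborhood of \(P\) in a Euclidean space of high dimension. The horizon then has the homotopy groups and the cohomology ring of \(P\) in degrees below \(l\).
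\item
Each of the unit normal bundles in \cite{DL} becomes a stationary vacuum horizon after multiplication by simply connected spheres. So does every closed orientable \(3\)-manifold, and every homotopy sphere.
\end{itemize}

The proof has two independent parts. The first is an existence theorem for minimal submanifolds. A critical submanifold for a (weighted) volume functional, invariant under a compact symmetry group \(G\), is called \emph{\(G\)-nondegenerate} if it has no nonzero \(G\)-invariant Jacobi fields.

\begin{thm}\label{thm:minimal}
Given \(X\) and \(l\), there is a manifold \(Y\) of the form described in Theorem \ref{thm:main} such that \(X\times Y\) embeds as a minimal submanifold of the unit sphere of a Hermitian vector space. This submanifold is invariant and nondegenerate with respect to a compact group of unitary and antiunitary maps which contains the scalars \(e^{it}\).
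\end{thm}

In particular, closed minimal submanifolds of round spheres can have any finitely presented fundamental group. The idea is to write \(X\) as an intersection of quadrics, and to design a representation of a compact group in which the volume of the orbits of a certain type is largest along this intersection, with a sharp peak. The union of the orbits through \(X\) can then be perturbed to a minimal submanifold. The reduction to an orbit space is that of Hsiang and Lawson \cite{HL}, and we use the standard immersions of spheres \cite{dCW}. Building an arbitrary algebraic set from copies of one mechanism is an idea familiar from universality theorems for linkages \cite{KM}.

The second part thickens a submanifold to a black hole. Let \(\xi(x)=Ax\) with \(A\in\mathfrak{so}(n)\). Let \(G\subset O(n)\) be a closed subgroup which contains the flow of \(\xi\) and whose elements map \(\xi\) to \(\pm\xi\). A closed embedded \(G\)-invariant submanifold \(S\subset\{|\xi|<1\}\) of dimension \(m\geq1\) and codimension \(q=n-m\) is \emph{balanced} if it is critical for
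\begin{equation}\label{eq:action}
\int_S\alpha^{q-2},\qquad \alpha=\sqrt{1-|\xi|^2}.
\end{equation}
This means that \(\vec H=(q-2)\nabla^\perp\log\alpha\), where \(\vec H\) is the mean curvature vector. The functional \eqref{eq:action} is the blackfold action \cite[(2.12)]{EHNO}, and the following statement makes the prediction of that paper rigorous.

\begin{thm}\label{thm:gluing}
Let \(S\subset\R^n\) be balanced and \(G\)-nondegenerate, with \(q\geq3\). Then there is a stationary vacuum black hole with horizon diffeomorphic to the unit normal bundle \(UNS\).
\end{thm}

We glue a Schwarzschild metric of size \(\eps\) into each normal space of \(S\). Because of the Gregory--Laflamme mode \cite{GL}, one cannot expect the linearized equation to be invertible for all small \(\eps\). We therefore solve the equation to very high order and then select good values of \(\eps\). This strategy comes from Malchiodi and Montenegro \cite{MM} and Mahmoudi, Mazzeo and Pacard \cite{MMP}. We treat the horizon with imaginary time as in \cite{GH}, and the ergoregion with the rotational symmetry as in \cite{AKW}.

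\subsection*{Overview of the paper}

Section \ref{sec:resonances} contains a lemma for selecting parameters, which is used in both parts. In Section \ref{sec:balanced} we prove Theorem \ref{thm:minimal} and obtain balanced submanifolds from it.

In Section \ref{sec:fibre} we analyze the linearized Einstein equations at the Schwarzschild metric. In Section \ref{sec:approximate} we construct approximate solutions, and in Section \ref{sec:linear} we invert their linearized operator. Theorems \ref{thm:gluing} and \ref{thm:main} are proved in Section \ref{sec:proof}.

\section{Avoiding resonances}\label{sec:resonances}

We will twice meet a singular perturbation problem in which eigenvalues of the linearized operator cross zero as the parameter varies. In this section we show how to find good parameters, and we treat the first of the two problems.

\begin{lem}\label{lem:selection}
Let \(\Lambda\geq2\), and let \(T_s\), \(s\in[1,2]\), be a \(C^1\) family of bounded self-adjoint operators with \(\|T_s'\|\leq\Lambda\). Suppose that for every \(s\) the spectral subspace of \(T_s\) for \([-1/\Lambda,1/\Lambda]\) has dimension at most \(\Lambda\), and that \(\langle T_s'h,h\rangle\geq\|h\|^2/\Lambda\) on this subspace. Then \(\|T_s^{-1}\|\leq20\Lambda^5\) for some \(s\).
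\end{lem}
\begin{proof}
There is a number \(c\in(0,1/\Lambda)\) with distance at least \(1/(4\Lambda^2)\) from \(0\) and from the spectrum of \(|T_1|\). For \(1\leq s\leq1+1/(8\Lambda^3)\) the points \(\pm c\) stay outside the spectrum of \(T_s\). Hence the spectrum in \((-c,c)\) consists of a fixed number of eigenvalues, at most \(\Lambda\) when counted with multiplicity. Listed in increasing order they are Lipschitz functions of \(s\), and by first order perturbation theory their derivatives are at least \(1/\Lambda\) almost everywhere. The set of \(s\) for which one of them lies in \([-\mu,\mu]\) thus has measure at most \(2\mu\Lambda^2\). For \(\mu=1/(20\Lambda^5)\) this is less than the length of the interval.
\end{proof}

\begin{prop}\label{prop:peak}
Let \(X_0\) be a closed submanifold of positive dimension in a Euclidean space. Let \(\Phi\) be a smooth function such that \(\Phi\) and \(d\Phi\) vanish along \(X_0\), and the Hessian \(\Theta\) of \(\Phi\) is positive definite on the normal bundle. Then for some \(t>0\) the functional \(\mathcal A_t(X)=\int_Xe^{-t\Phi}\) has a nondegenerate critical point which is a normal graph over \(X_0\). It can be chosen in any given neighborhood of \(X_0\).
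\end{prop}
\begin{proof}
The graph of a normal field \(f\) is critical if \(\nabla^\perp\Phi=-t^{-1}\vec H\). The left hand side vanishes for \(f=0\), and its linearization there is the invertible bundle map \(\Theta\). Hence the equation has a formal solution in powers of \(1/t\). For any \(K\), truncating this series gives a polynomial \(f_t\) in \(1/t\), without constant term, for which \(\mathcal A_t'(f_t)=O(t^{-K})\) in every \(C^j\) norm.

On the graph of \(f_t\) we have \(t\,d\Phi=O(1)\) and \(t\Phi=O(1/t)\). Therefore
\begin{multline*}
\mathcal A_t''(f_t)(u,u)=\int_{X_0}|\nabla u|^2-t\,\Theta(u,u)\\
+t^{-1}c_2(\nabla u,\nabla u)+c_1(u,\nabla u)+c_0(u,u),
\end{multline*}
with coefficients \(c_i\) which are smooth in \(1/t\) up to \(1/t=0\). Let \(t=st_0\) with \(t_0\) large, and let \(T_s\) represent \(-\mathcal A_t''(f_t)\) with respect to the norm \(\|u\|^2=\int|\nabla u|^2+t_0|u|^2\). Put \(\Lambda=t_0^{\dim X_0}\). On the spectral subspace in Lemma \ref{lem:selection} we have \(\int|\nabla u|^2\leq Ct_0\int|u|^2\). By Weyl's law its dimension is at most \(C\sqrt\Lambda\), and on it
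\[
\langle T_s'u,u\rangle=t_0\int\Theta(u,u)+o(1)\|u\|^2\geq c\|u\|^2 .
\]

The lemma and elliptic estimates now give arbitrarily large \(t\) for which \(\mathcal A_t''(f_t)\colon C^{2,1/2}\to C^{0,1/2}\) has an inverse bounded by a power of \(t\). The second derivative of \(\mathcal A_t'\) near \(f_t\) is also bounded by a power of \(t\), and neither exponent depends on \(K\). For large \(K\), the contraction principle gives a critical point within distance \(t^{-K/2}\) of \(f_t\), at which the linearization is still invertible.
\end{proof}

\section{Balanced submanifolds with prescribed topology}\label{sec:balanced}

In this section we approximate the weight \(e^{-t\Phi}\) in Proposition \ref{prop:peak}, for a suitable \(\Phi\), by the volume of orbits in a representation. This proves Theorem \ref{thm:minimal}. We then pass from minimal to balanced submanifolds.

\begin{proof}[Proof of Theorem \ref{thm:minimal}]
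We say that a compact set is \emph{cut out} by a system of functions if it is a union of components of their common zero set and their differentials are linearly independent along it.

\stepheader{Step 1: Quadratic equations for \(X\)}
Embed \(X\) in a Euclidean space with trivial normal bundle. It is then cut out by smooth functions on a tubular neighborhood. Approximating these in \(C^1\), we find a diffeomorphic copy of \(X\) which is cut out by polynomials, as in \cite{Seifert}.

Since \(2uv=(u+v)^2-u^2-v^2\), every polynomial can be computed by repeatedly forming affine combinations and squares. Introduce a new variable, together with its defining equation, for each intermediate result. This preserves independence of the differentials. After a translation and a rescaling we obtain a copy of \(X\) in the cube \((0,1/4)^N\), which is cut out by \(N-\dim X\) affine combinations of
\[
a_1,\dots,a_N,\ a_1^2,\dots,a_N^2 .
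\]

\stepheader{Step 2: The function \(\Phi\)}
Fix an integer \(d>l\), with \(d=6\) if \(l\leq5\). Let \(\St\) be the Stiefel manifold of orthonormal pairs \((u,v)\) in \(\R^{d+2}\). It is \((d-1)\)-connected, and it is \(S^7\times S^6\) for \(d=6\). The group \(O(d+2)\times\{\pm1\}^2\) acts on it, where the signs multiply \(u\) and \(v\). Under the stabilizer of \((e_1,e_2)\), the tangent space splits into three inequivalent nontrivial irreducible summands of dimensions \(1,d,d\). They are spanned by the infinitesimal rotations in the planes \(e_1e_2\), \(e_1e_j\) and \(e_2e_j\) with \(j\geq3\).

For \((x_1,x_2,x_3,a,b)\in\R^5\) consider the four maps
\begin{equation}\label{eq:four}
x_1u,\qquad x_2v,\qquad x_3\,u\wedge v,\qquad a\,uu^T+b\,vv^T-\frac{a+b}{d+2}I .
\end{equation}
They take values in \(\R^{d+2}\), \(\R^{d+2}\), \(\Lambda^2\R^{d+2}\), and the tracefree symmetric matrices with the norm \(|T|^2=\frac12\tr T^2\). They are equivariant when the signs act on the targets in the evident way. In each target, the vectors fixed by the stabilizer are exactly the values of \eqref{eq:four} at \((e_1,e_2)\). This gives \(\R^5\) a Euclidean structure and splits it orthogonally into four \emph{blocks}, three lines and a plane.

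The rotations in the three tangent summands move the quadruple \eqref{eq:four} with squared speeds
\[
Q_1=x_1^2+x_2^2+(a-b)^2,\quad Q_2=x_1^2+x_3^2+a^2,\quad Q_3=x_2^2+x_3^2+b^2 .
\]
A direct computation gives
\begin{equation}\label{eq:casimir}
Q_1+dQ_2+dQ_3=(d+1)(x_1^2+x_2^2)+2d\,x_3^2+2(d+2)\,|(a,b)|^2,
\end{equation}
where \(|(a,b)|^2=\frac12\big(a^2+b^2-\frac{(a+b)^2}{d+2}\big)\) is the norm of the fourth block.

Let \(E=(\R^5)^N\), and let \(\pi_j\) be the projections onto its \(4N\) blocks. Call a function on \(E\) \emph{diagonal} if it is an affine combination of the \(|\pi_jx|^2\). In each copy of \(\R^5\) impose the equations \(Q_1=Q_2=Q_3=1\). For \((a,b)\) near \([0,1/4]^2\) they have a unique solution with \(x_1,x_2,x_3>0\), and they express \(a^2\), \(b^2\) and \(ab\) as diagonal functions. We can therefore impose \(b=1/4\) by a diagonal equation. After that both \(a\) and \(a^2\) agree with diagonal functions, so the equations from Step 1 can be imposed by diagonal functions too.

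We have now cut out a copy \(X_0\) of \(X\) in the open positive orthant of \(E\). Denote the defining functions by \(C_i\). They are the \(3N\) functions \(Q_1-1,Q_2-1,Q_3-1\), to which we assign multiplicities \(d_i=1,d,d\), and \(2N-\dim X\) diagonal functions, to which we assign \(d_i=1\). Scale the latter so that the coefficients of the \(|\pi_jx|^2\) lie in \([-1,1]\). Finally define one more function \(C_0\), with a large integer multiplicity \(d_0\), by requiring
\begin{equation}\label{eq:sumrule}
\sum_{i\geq0}d_iC_i=0 .
\end{equation}
By \eqref{eq:casimir} it is diagonal, and its coefficients also lie in \([-1,1]\). Altogether at most \(2N\) of the \(C_i\) are diagonal.

The function \(\Phi=\sum d_iC_i^2\) satisfies the hypotheses of Proposition \ref{prop:peak}. We fix \(t>0\) and a nondegenerate critical point \(X_1\cong X\) of \(\int e^{-t\Phi}\) in the open positive orthant.

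\stepheader{Step 3: The representation}
For a large integer \(k\) let
\[
Y=(\St^N)^{\Z/k}\times\prod_{C_i\text{ diagonal}}S^{kd_i}\times S^{2k-1}.
\]
This manifold is \(l\)-connected. We write the coordinates of \(y\in Y\) as \((u_{g,s},v_{g,s})\), \(y_i\) and \(z\in\C^k\), where \(1\leq g\leq N\) and \(s\in\Z/k\). Let \(G\) be generated by the groups acting on the individual Stiefel factors, the orthogonal groups of the spheres \(S^{kd_i}\), the unitary and antiunitary maps of \(\C^k\), and the cyclic shifts \(y\mapsto s\cdot y\) of the index in \(\Z/k\). It acts transitively on \(Y\). Let \(H\) be the stabilizer of a point \(y_*\) all of whose Stiefel coordinates are \((e_1,e_2)\). It fixes no nonzero vector in \(T_{y_*}Y\).

Let \(\hat E=\R\oplus E\), where the new line is the block \(j=0\). For \(\hat x\in\hat E\) put \(T_0(\hat x,y)=\pi_0\hat x\). If \(j\) is a block in the \(g\)-th copy of \(\R^5\), let \(T_j(\hat x,y)\) be the corresponding expression in \eqref{eq:four}, evaluated at \((u_{g,0},v_{g,0})\). Define the unit vectors
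\[
\beta(y)=\bigotimes_{g}u_{g,1}\otimes v_{g,2}\otimes(u_{g,3}\wedge v_{g,3}),
\qquad
\sigma_j(y)=\bigotimes_iP_{\ell_{ij}}(y_i).
\]
Here \(P_\ell(y_i)\) is the normalized zonal harmonic with pole \(y_i\), in the space of spherical harmonics of degree \(\ell\geq1\). The degrees \(\ell_{ij}\) will be chosen in Step 4, but we prescribe their parities now. There are \(2N\) blocks of the third or fourth kind in \eqref{eq:four}, so we can assign to each diagonal \(C_i\) its own block \(j(i)\) among these. We require that \(\ell_{ij}\) is odd exactly when \(j=j(i)\).

With tensor products over \(\R\), put
\[
\mathcal F(\hat x,y)=\frac1{\sqrt k}\bigoplus_{s\in\Z/k}\ \bigoplus_j\ z\otimes\sigma_j(y)\otimes\beta(s\cdot y)\otimes T_j(\hat x,s\cdot y).
\]
The target \(\mathbb V\) is the corresponding sum of tensor products of representations, and \(\mathcal F\) is \(G\)-equivariant. The factor \(\C^k\) makes \(\mathbb V\) a Hermitian space on which \(G\) acts as required in the theorem. In each summand, distinct tensor factors are representations of distinct factors of the group, so their fixed subspaces multiply. Taking the shifts into account, we see that \(\mathcal F(\cdot,y_*)\) is an isometry of \(\hat E\) onto the fixed subspace \(\mathbb V^H\).

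The map \(\mathcal F\) is injective on the product of the open positive orthant with \(Y\). Indeed, a nonzero tensor product determines its unit factors up to sign, and \(P_\ell(y_i)\) up to sign determines \(y_i\) up to sign. So two points with the same image have the same \(u_{g,s}\), \(v_{g,s}\), \(y_i\), \(z\) up to sign, and then the same \(\hat x\) by positivity. The block \(j=0\) shows that they have the same \(z\otimes\beta(s\cdot y)\) for every \(s\). The blocks of the first two kinds then fix the signs of all \(u_{g,s}\) and \(v_{g,s}\), and hence that of \(z\). Finally, the block \(j(i)\) fixes the sign of \(y_i\).

\stepheader{Step 4: The volume of the orbits}
Let \(|\hat x|=1\). Since each tensor factor has constant length, \(\mathcal F(\hat x,\cdot)\) induces a product metric on \(Y\). On \(S^{2k-1}\) it is the round metric. On \(S^{kd_i}\) it is the round metric multiplied by
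\begin{equation}\label{eq:spherefactor}
\sum_j\frac{\ell_{ij}(\ell_{ij}+kd_i-1)}{kd_i}\,|\pi_j\hat x|^2 .
\end{equation}
On the Stiefel factor with index \((g,s)\), the rotations in the three tangent summands have squared lengths \((2+Q_c(\hat x))/k\) for \(c=1,2,3\), with \(Q_c\) evaluated in the \(g\)-th copy of \(\R^5\). The term \(2\) is the contribution of \(\beta\).

Define \(\mu,\lambda>0\) by \(k\mu^2=4t\) and \(\mu=\lambda^2/(2+\lambda^2)\), so that both tend to zero as \(k\to\infty\). On the unit sphere of \(\hat E\) use the chart
\[
\hat x=\big(\sqrt{1-\lambda^2|x|^2},\ \lambda x\big),\qquad x\in E .
\]
Then \(2+Q_c(\hat x)=(2+\lambda^2)(1+\mu(Q_c(x)-1))\). For a diagonal function \(C_i=c_i+\sum_jc_{ij}|\pi_jx|^2\), with \(c_{i0}=0\), we have
\[
1+\mu C_i(x)=\sum_j(1+\mu c_i+\mu\lambda^{-2}c_{ij})\,|\pi_j\hat x|^2 .
\]
These coefficients are positive for large \(k\), since \(\mu\lambda^{-2}<1/2\). For fixed \(k\), we can choose large degrees \(\ell_{ij}\) of the prescribed parities so that the coefficients in \eqref{eq:spherefactor} are as nearly proportional to them as we like. Up to a constant factor and an arbitrarily small error, the volume \(W(x)\) of the orbit is then
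\[
\prod_{i}(1+\mu C_i)^{kd_i/2}
=\exp\Big(\frac{k\mu}2\sum_id_iC_i-\frac{k\mu^2}4\sum_id_iC_i^2+O(k\mu^3)\Big).
\]
By \eqref{eq:sumrule} this converges to \(e^{-t\Phi}\) as \(k\to\infty\), smoothly on compact subsets of \(E\). At the same time \(\lambda^{-2}\) times the round metric converges to the Euclidean metric. By the implicit function theorem, for large \(k\) the functional \(\int W\) on the unit sphere of \(\hat E\) has a nondegenerate critical point \(X_2\) which in our chart is close to \(X_1\).

\stepheader{Step 5: Minimality}
The subspace \(\mathbb V^H\) is orthogonal to the orbits through its points, since \(H\) fixes no nonzero vector in \(T_{y_*}Y\). Together with Steps 3 and 4, this shows that \(L=\mathcal F(X_2\times Y)\) is an embedded copy of \(X\times Y\) with volume \(\int_{X_2}W\). A \(G\)-invariant normal field of \(L\) takes values in \(\mathbb V^H\) along \(X_2\). Hence the invariant variations of \(L\) in the unit sphere of \(\mathbb V\) are exactly those induced by variations of \(X_2\) in the unit sphere of \(\hat E\). The mean curvature vector is invariant, so \(L\) is minimal, and it is \(G\)-nondegenerate because \(X_2\) is nondegenerate.
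\end{proof}

\begin{lem}\label{lem:balanced}
Let \(L^m\) be a minimal submanifold of the unit sphere of \(\mathbb V\), invariant and nondegenerate for a group \(G\) as in Theorem \ref{thm:minimal}. On \(\R^n=\mathbb V\oplus\mathbb V^\perp\) let \(\xi(v,v')=(iv,0)\), and let \(\{\pm1\}\) act on \(\mathbb V^\perp\). For all sufficiently large \(n\), the submanifold \(S=\sqrt{m/(n-2)}\,L\) is balanced and \(G\times\{\pm1\}\)-nondegenerate.
\end{lem}
\begin{proof}
Invariant normal fields take values in \(\mathbb V\). With \(s=\log|v|\), the functional \eqref{eq:action} on \(\mathbb V\) is the volume in the product of the \(s\)-axis with the unit sphere, weighted by \(e^{\psi(s)}\), where
\[
\psi(s)=ms+\frac{q-2}2\log(1-e^{2s}).
\]
At \(e^{2s}=m/(n-2)\) we have \(\psi'=0\) and \(-\psi''=2m(n-2)/(n-m-2)\). Hence \(S\) is balanced. Up to a constant, its second variation is the direct sum of the second variation of \(L\) in the sphere and the form \(\int_L|\nabla u|^2+\psi''u^2\) on functions. The numbers \(-\psi''\) decrease strictly to \(2m\) as \(n\to\infty\), so only finitely many of them are eigenvalues of the Laplacian of \(L\).
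\end{proof}

\section{The linearized equations at the Schwarzschild metric}\label{sec:fibre}

We now turn to Theorem \ref{thm:gluing}, and the notation of the previous two sections is no longer in force. This section describes the kernel and the negative modes of the linearized Einstein operator in the normal spaces of \(S\).

Let \(\delta=-\operatorname{div}\), let \(\delta^*\) be the symmetrized covariant derivative, let \(B=\delta+\frac12d\tr\), and let \(\Delta_L=\nabla^*\nabla+\cdots\) be the Lichnerowicz Laplacian. We will use the standard identities (see \cite[Chapter 1]{Besse})
\begin{equation}\label{eq:identities}
\begin{gathered}
\Ric'(h)=\tfrac12\Delta_Lh-\delta^*Bh,\qquad B\Ric=0,\qquad 2B\delta^*=\nabla^*\nabla-\Ric,\\
\Delta_L\delta^*\beta=\delta^*\nabla^*\nabla\beta+\Ric*\nabla\beta+\nabla\Ric*\beta,
\end{gathered}
\end{equation}
where \(*\) denotes contractions. They are algebraic in the derivatives of the metric, so they hold for complex-valued metrics too.

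The Riemannian Schwarzschild manifold is \(F=\C\times S^{q-1}\) with the smooth Ricci flat metric
\[
g_F=V\,d\vartheta^2+V^{-1}dR^2+R^2\gS,\qquad V=1-R^{2-q}.
\]
The coordinate on \(\C\) is \(\sqrt{R-1}\,e^{i(q-2)\vartheta/2}\), and points of the sphere are denoted by \(\nu\). All tensors on \(F\) are assumed to be independent of \(\vartheta\). They are called \emph{even} or \emph{odd} according to their behaviour under \(\vartheta\mapsto-\vartheta\). We write \(h=O(R^\mu)\) if \(|\nabla^jh|\leq C_jR^{\mu-j}\) for all \(j\).

Let \(L_F\) be the Lichnerowicz Laplacian of \(\R^m\times F\), acting on symmetric \(2\)-tensors which are constant along \(\R^m\). At infinity it is the componentwise Laplacian of \(\R^q\), up to terms which are smaller by a factor \(R^{2-q}\). By the standard theory \cite{LM}, \cite{Bartnik}, for \(0<\mu<q-2\) it is a Fredholm operator from the weighted H\"older spaces with decay \(R^{-\mu}\) to those with decay \(R^{-\mu-2}\). Its kernel does not depend on \(\mu\), and its image is the \(L^2\)-annihilator of the kernel.

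For \(v\in\R^q\) let \(z_v=R\,\nu\cdot v\). Solving the radial equation for degree one gives a harmonic function
\begin{equation}\label{eq:harmonic}
\hat z_v=\Big(R-\frac{R^{3-q}}{2(q-2)}+O(R^{2-q})\Big)\nu\cdot v
\end{equation}
on \(F\). Its Hessian \(Z_v=\nabla^2\hat z_v=O(R^{1-q})\) is an infinitesimal translation of the black hole. It is even, tracefree and divergence free, and \(L_FZ_v=0\). The statement about the kernel in the next proposition is a form of perturbative uniqueness, compare \cite{Kodama}. We include a proof.

\begin{prop}\label{prop:kernel}
The kernel of \(L_F\) is \(\{Z_v\mid v\in\R^q\}\). The sum \(\Neg\) of the negative eigenspaces of \(L_F\) in \(L^2\) is finite dimensional and consists of even, exponentially decaying tensors on \(F\).
\end{prop}
\begin{proof}
Since \(q\geq3\), the Hardy inequality \(\int R^{-2}|h|^2\leq C\int|\nabla h|^2\) holds on \(F\). The curvature is \(O(R^{-q})\), so the quadratic form of \(L_F\) is a compact perturbation of \(\int|\nabla h|^2\). Hence \(\Neg\) is finite dimensional. Its elements decay exponentially because the essential spectrum is \([0,\infty)\).

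Let \(h\) be a decaying eigentensor with eigenvalue at most zero. The trace of \(h\), its divergence, and its components with an index in \(\R^m\) satisfy the same equation with \(\nabla^*\nabla\) in place of \(L_F\). They vanish by the maximum principle, so \(\Ric'(h)=\frac12L_Fh\).

If \(h\) is odd then \(h=2V\,d\vartheta\,\beta\) for a smooth one-form \(\beta\) with \(\beta(\partial_\vartheta)=0\). The Kaluza--Klein formula \(\Ric'(h)(\partial_\vartheta,\cdot)=\frac12\delta(V\,d\beta)\) gives
\[
\int_F\langle\Ric'(h),h\rangle=\int_FV|d\beta|^2 .
\]
Hence the eigenvalue is zero and \(\beta=d\psi\), which means that \(h=\Lie_{\psi\partial_\vartheta}g_F\). In particular \(\Neg\) is even.

We claim that every \(h\) in the kernel equals \(\Lie_\Xi g_F\) for a vector field \(\Xi=O(R^{1/2})\). We have just seen this for odd \(h\). By separation of variables we may assume that \(h=O(R^{-1/2})\) is even and built from a single tensor, vector or scalar harmonic on \(S^{q-1}\).

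\stepheader{Tensor and vector harmonics}
A tracefree tensor tangent to the spheres satisfies \(L_Fh=\nabla^*\nabla h+2R^{-q}h\), so tensor harmonics do not occur. For a divergence free vector harmonic \(\mathbb Y\), we remove the mixed components of \(h\) with a field \(\Xi=e(R)\mathbb Y\), where \(e=O(R^{-1/2})\). What remains is \(c(R)R^2\Lie_{\mathbb Y}\gS\). If \(\Lie_{\mathbb Y}\gS\neq0\), the Codazzi equation gives \(c'=0\), and \(c=0\) by decay.

\stepheader{Scalar harmonics}
Let \(\mathbb Y\) have degree \(\ell\). With a smooth field \(\Xi=c(R)\mathbb Y\partial_R+e(R)\nabla^{\mathbb S}\mathbb Y=O(R^{1/2})\) we remove the tracefree angular part and the mixed part of \(h\). We are left with a solution of \(\Ric'(h)=0\) of the form
\[
h=2\mathbb Y\,(h_0V\,d\vartheta^2+h_1V^{-1}dR^2+h_2R^2\gS),
\]
where the \(h_j=O(R^{-1/2})\) are smooth on \([1,\infty)\).

A static vacuum metric \(e^{2U}d\vartheta^2+e^{-2U/(q-2)}\hat g\) satisfies \(\Ric(\hat g)=\frac{q-1}{q-2}dU^2\). For \(g_F\) we have \(\hat g=ds^2+\varrho^2\gS\) with \(\varrho=RV^{1/(2q-4)}\), and \(U'=dU/ds\) is a positive multiple of \(\varrho^{1-q}\). The variation of \(\hat g\) is \(2\mathbb Y(a_1ds^2+a_2\varrho^2\gS)\), where \(a_j=h_j+h_0/(q-2)\). Put \(a_3=-\frac{q-1}{q-2}U'h_0\). For \(\ell\geq1\) the linearized Codazzi and Gauss equations of the spheres read
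\begin{equation}\label{eq:ode}
\begin{split}
a_2'&=\frac{\varrho'}\varrho a_1+\frac{a_3}{q-2},\\
a_3'+2(q-1)\frac{\varrho'}\varrho a_3&=-\frac{q-1}{q-2}U'^2a_1+\frac{(q-2)(\ell-1)(\ell+q-1)}{\varrho^2}a_2 .
\end{split}
\end{equation}

If \(\ell\geq2\), the tracefree angular equation gives \(a_1=-(q-3)a_2\). Then \(b_2=\varrho^{q-3}a_2\) and \(b_3=\varrho^{2q-2}a_3\) satisfy
\[
b_2'=\frac{\varrho^{-q-1}}{q-2}b_3,\qquad b_3'=\Psi b_2\quad\text{with }\Psi\geq\varrho^{q-1}.
\]
The product \(b_2b_3\) tends to zero as \(R\to1\), and it is strictly increasing unless \(h=0\). So if \(h\neq0\), we may assume that \(b_2\) and \(b_3\) are positive and increasing. For large \(R\) this gives \(b_3\geq cR^q\), that is, \(|h_0|\geq cR\), which is a contradiction.

If \(\ell=1\), the fields \(\Xi\) with \(c=-R^2V\,\partial_Re\) preserve the form of \(h\). They change \((h_0,h_1,h_2)\) by
\[
\Big(-\tfrac12R^2\,\partial_RV\,\partial_Re,\quad \sqrt V\,\partial_R(c/\sqrt V),\quad c/R-e\Big).
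\]
We choose \(\partial_Re\) to remove \(h_0\). Then \eqref{eq:ode} shows that \(a_1=0\) and that \(a_2\) is a constant, which we remove by adding a constant to \(e\). So \(h=\Lie_\Xi g_F\), and the formulas for \(h_1\) and \(h_2\) show that \(\Xi=O(R^{1/2})\).

If \(\ell=0\), take \(\mathbb Y=1\) and \(\Xi=R(h_2-h_2(1))\partial_R\). The solution \(h-\Lie_\Xi g_F-2h_2(1)g_F\) has no angular part. By the linearized Birkhoff theorem it is a variation of the mass together with a rescaling of \(\vartheta\), and smoothness at \(R=1\) excludes both. The decay of \(h_0\) now gives \(h_2(1)=0\). This proves the claim.

\stepheader{Conclusion}
Since \(Bh=0\) we have \(\nabla^*\nabla\Xi=0\). The Cartesian components of \(\Xi=O(R^{1/2})\) thus have Euclidean Laplacian \(O(R^{-5/2})\), and so they converge at infinity. By the maximum principle \(\Xi\) is a linear combination of \(\partial_\vartheta\) and the fields \(\nabla\hat z_v\).
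\end{proof}

Fix compactly supported even tensors \(\tZ_v\), depending linearly and \(O(q)\)-equivariantly on \(v\), such that
\[
\int_F\langle\tZ_v,Z_{v'}\rangle=v\cdot v',\qquad \tZ_v\perp\Neg .
\]
Let \(P_\Neg\) be the \(L^2\)-projection onto \(\Neg\). On the orthogonal complement of \(\Neg\) the quadratic form of \(L_F\) is nonnegative, with null space \(\{Z_v\}\). Since it is a compact perturbation of a coercive form, we get
\begin{equation}\label{eq:coercive}
\int_F|\nabla h|^2+R^{-2}|h|^2\leq C\int_F\langle L_Fh,\bar h\rangle+C'|P_\Neg h|^2
\end{equation}
for all compactly supported complex \(h\) orthogonal to the \(\tZ_v\).

The balancing condition will come from the next lemma. Fix a smooth function \(\chi\) with values in \([0,1]\), equal to \(1\) on \([0,1]\) and to \(0\) on \([2,\infty)\). Let \(\psi=1-\chi(R/2)\), and let \(c_q\) be the period of \(\vartheta\) times the volume of \(S^{q-1}\).

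\begin{lem}\label{lem:flux}
We have
\begin{align*}
\int_F\langle\nabla^2(\psi z_v),Z_{v'}\rangle&=\frac{c_q}2\,v\cdot v',\\
\int_F\langle\Ric'(\psi z_v\,d\vartheta^2),Z_{v'}\rangle&=-\frac{(q-1)c_q}4\,v\cdot v' .
\end{align*}
\end{lem}
\begin{proof}
By equivariance we may take \(v=v'\) of unit length. Since \(Z_v\) is divergence free, \(\int\langle\delta^*\beta,Z_v\rangle\) has the same value for all one-forms \(\beta\) asymptotic to \(dz_v\). For \(\beta=d\hat z_v\) it is the flux of \(\frac12\nabla|\nabla\hat z_v|^2\) at infinity. By \eqref{eq:harmonic}, the spherical mean of \(|\nabla\hat z_v|^2\) is \(1-R^{2-q}/(q-2)+O(R^{1-q})\), so the flux is \(c_q/2\).

For \(p=\psi z_vd\vartheta^2\), the one-form \(Bp\) is asymptotic to \(\frac12dz_v\). Hence the term \(-\delta^*Bp\) in \eqref{eq:identities} contributes \(-c_q/4\). Since \(Z_v(\partial_\vartheta,\partial_\vartheta)\) is asymptotic to \(\frac{q-2}2R^{1-q}\nu\cdot v\), Green's formula shows that \(\frac12L_Fp\) contributes \(-(q-2)c_q/4\).
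\end{proof}

\section{Approximate solutions}\label{sec:approximate}

In this section we construct metrics which solve a gauge fixed Einstein equation up to any given power of \(\eps\). From now on \(S\), \(\xi\) and \(G\) are as in Theorem \ref{thm:gluing}.

In coordinates rotating with \(\xi\), the Minkowski metric is \(-dt^2+|dx+\xi\,dt|^2\). With \(t=i\tau\) it becomes the flat complex metric
\[
\eta=d\tau^2+\sum_j(dx^j+i\xi^jd\tau)^2=\alpha^2(d\tau+i\omega)^2+\gamma .
\]
The second expression is valid where \(|\xi|<1\), with \(\omega=\xi^\flat/\alpha^2\) and \(\gamma=|dx|^2+\alpha^2\omega^2\).

We parametrize a neighborhood of \(S\) by \(y+\alpha(y)z\), where \(z\in N_yS\) and \(r=|z|\leq5r_0\), for a small fixed \(r_0\). The \emph{tube} is the set \(\{r<4r_0\}\), and \(\{r\geq r_1\}\) denotes the whole complement of \(\{r<r_1\}\). Let \(\tau\) have period \(4\pi\eps/(q-2)\), and let \(M_\eps\) be obtained from \(S^1\times\{r\geq\eps\}\) by collapsing the circles over \(\{r=\eps\}\). The coordinates
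\[
\vartheta=\tau/\eps,\qquad R=r/\eps,\qquad \nu=z/r
\]
identify the tube in \(M_\eps\) with an open subset of the bundle over \(S\) with fibre \(F\) associated to \(NS\). This makes \(M_\eps\) a smooth manifold.

The group \(G\) acts on \(M_\eps\), where elements which reverse \(\xi\) also reverse \(\tau\). All tensors on \(M_\eps\) are complex-valued and independent of \(\tau\). We call a tensor \emph{invariant} if it is \(G\)-invariant and is mapped to its complex conjugate by \(\tau\mapsto-\tau\). Note that invariant functions are real.

In the tube, let \(\alpha\), \(\omega\) and \(\gamma\) denote the restrictions to \(S\), pulled back by the projection. With \(D\) the normal connection, put
\begin{align*}
\eta^0&=\gamma+\alpha^2\big((d\tau+i\omega)^2+dr^2+r^2|D\nu|^2\big),\\
g^0&=\gamma+\alpha^2\big(V(R)(d\tau+i\omega)^2+V(R)^{-1}dr^2+r^2|D\nu|^2\big).
\end{align*}
The tensor \(\eta-\eta^0\) is smooth in \((y,z)\) and vanishes for \(z=0\). With \(\zeta=\chi(r/r_0)\), our first approximation is the invariant metric
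\[
b=\begin{cases}
g^0+\psi\,(\eta-\eta^0)&\text{for }r\leq r_0,\\
\eta+\zeta\,(g^0-\eta^0)&\text{for }r\geq4\eps .
\end{cases}
\]

We describe tensors in two ways. The \emph{outer components} are those in the coframe \(d\tau\), \(dx^j+i\xi^jd\tau\). This coframe is \(\eta\)-parallel in the \(x\)-directions. The remaining dual vector \(\partial_\tau-i\xi\) is parallel, and its Lie derivative annihilates invariant tensors. Hence the Laplacian of \(\eta\) acts on the outer components of an invariant tensor as the Euclidean Laplacian of \(\R^n\).

The \emph{inner components} of a tensor in the tube are obtained by replacing \(d\tau+i\omega\) with \(\eps\,d\vartheta\), splitting off \(T_yS\) with the normal connection, and dividing lengths in the fibre by \(\eps\alpha\). For each \(y\) they form a translation invariant tensor on \(T_yS\times F_y\). For \(g^0\) this tensor is \(\gamma_y+g_F\). For an invariant tensor, its even part is real and its odd part is imaginary. We use the same symbol for a tensor and its inner components. In particular a normal field \(f\) on \(S\) defines tensors \(Z_f\) and \(\tZ_f\). We denote by \(\nabla^F\) and \(\nabla^S\) the covariant derivatives of the inner components along \(F\) and along \(S\).

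Let \(\rho\) be a smooth positive function equal to \(r\) in the tube and to \(|x|\) for large \(|x|\), and let \(w=(1+|x|^2)^{1-n/2}\). A family of tensors is \(O(u)\) if its components are bounded by a constant times \(u\), and remain so after any number of the following derivatives:
\begin{itemize}
\item \(R\nabla^F\), \(\nabla^S\) and \(\eps\partial_\eps\) applied to the inner components in the tube,
\item \(\rho\,\partial_x\) and \(\eps\partial_\eps\) applied to the outer components on \(\{r\geq r_0\}\).
\end{itemize}
For \(2\eps\leq r\leq4r_0\) it is equivalent to apply \(r\partial_x\), \(\eps\partial_\eps\) and smooth vector fields tangent to \(S\) to the outer components. For sections over \(S\) we use \(\nabla^S\) and \(\eps\partial_\eps\). The notation \(O(\eps^{j-}u)\) means \(O(\eps^{j'}u)\) for every \(j'<j\).

Every metric in this section and the next is \(g^0+O(r+\eps^{1-})\) in the tube. For such a metric the Koszul formula gives
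\begin{equation}\label{eq:connection}
\nabla=(\eps\alpha)^{-1}\nabla^F+\nabla^S+O(1+\eps^{1-}r^{-1}),
\end{equation}
since \(d\alpha\), \(d\omega\) and the curvature of \(D\) contribute bounded terms. Consequently
\begin{equation}\label{eq:model}
\Delta_Lu=(\eps\alpha)^{-2}L_Fu+O(\eps^{0-}r^{-1}R^\mu)\qquad\text{if }u=O(R^\mu).
\end{equation}

For a symmetric \(2\)-tensor \(e\) we define a normal field \(\Pi e\) by
\[
\Pi e\cdot v=\eps^2\int_{F_y}\zeta\,\langle e,Z_v\rangle,\qquad v\in N_yS .
\]

\begin{lem}\label{lem:projection}
If \(e=O(r^{-2})\) then \(\Pi e=O(1)\). If \(u=O(1)\) is a symmetric \(2\)-tensor and \(\beta=O(r^{-1})\) is a one-form, then \(\Pi(\Delta_Lu)\) and \(\Pi(\delta^*\beta)\) are \(O(\eps^{1-})\).
\end{lem}
\begin{proof}
After integration over the angles, \(|Z_v|\,dv_F\) is at most \(C\,dR\). This gives the first statement, and it shows that \(\Pi\) maps \(O(r^{-1})\) to \(O(\eps^{1-})\). By \eqref{eq:connection} and \eqref{eq:model} we may therefore replace \(\Delta_L\) and \(\delta^*\) by the rescaled operators of \(F\). Now integrate by parts on \(F\). Since \(L_FZ_v=0\) and \(\delta Z_v=0\), only terms with derivatives of \(\zeta\) remain, and these are \(O(\eps)\).
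\end{proof}

The next two lemmas hold whether or not \(S\) is balanced.

\begin{lem}\label{lem:force}
The tensor \(\Ric(b)\) is supported in the tube and is \(O(\eps r^{-2})\). Moreover
\[
\Pi\Ric(b)=\eps\,\mathcal B(S)+O(\eps^{2-}),\qquad
\mathcal B(S)=\frac{c_q}{2\alpha}\big(\vec H-(q-2)\nabla^\perp\log\alpha\big),
\]
where the normal gradient is that of the function in \eqref{eq:action}.
\end{lem}
\begin{proof}
Where \(R\geq4\), the components of \(b\) in the tube are smooth functions of \((r,R^{2-q},y,\nu)\), and hence so are those of \(r^2\Ric(b)\). The latter vanish for \(R^{2-q}=0\) because \(\eta\) is flat, and for \(r=0\) because \(\R^m\times F\) is Ricci flat. Where \(R\leq4\), the inner components of \(\eps^2\Ric(b)\) are smooth in \(\eps\) and vanish for \(\eps=0\). Thus
\[
\eps^2\Ric(b)=\eps E+O(\eps^2R^{2-q}),
\]
where \(E=O(R^{1-q})\) has inner components independent of \(\eps\). It remains to show that \(\int_F\langle E,Z_v\rangle=\mathcal B(S)\cdot v\).

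Fix \(y_0\in S\). Choose \(\gamma\)-normal coordinates \(y=\eps y'\) and a frame of \(NS\) which is parallel along rays from \(y_0\). Replace \(d\tau\) by the closed form \(d\tau+i\omega(y_0)\). This does not affect curvature computations, since nothing depends on \(\tau\). On compact sets we then have
\[
\eps^{-2}b=|dy'|^2+\alpha(y_0)^2g_F+\eps p+O(\eps^2),
\]
and the \(F\)-components of \(E\) are those of \(\alpha^{-2}\Ric'(p)\) at \(y'=0\).

The map \(\nu\mapsto-\nu\) changes the sign of \(Z_v\) and preserves \(g^0\). So only the part of \(p\) which changes sign contributes, and it comes from \(\psi(\eta-\eta^0)\). This part is \(-2\alpha\psi R\,\nu\cdot\II\), where \(\II\) is the second fundamental form of \(S^1\times S\) for \(\eta\) at \(y_0\). For this part, the \(F\)-components of \(\Ric'(p)\) are
\[
\Ric'_{g_F}(\alpha^{-2}p_{\vartheta\vartheta}\,d\vartheta^2)-\tfrac12\nabla^2\tr_{\R^m}p .
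\]
Lemma \ref{lem:flux} now gives
\[
\int_F\langle E,Z_v\rangle=\frac{c_q}{2\alpha}\big(\tr\II+(q-2)\alpha^{-2}\,\II(\partial_\tau,\partial_\tau)\big)\cdot v .
\]
Since \(\partial_\tau-i\xi\) is parallel, \(\tr\II=\vec H\). Since \(\partial_\tau\) is a Killing field of length \(\alpha\), we have \(\II(\partial_\tau,\partial_\tau)=-\alpha\nabla^\perp\alpha\).
\end{proof}

We also need to move \(S\). An \emph{admissible family} is a \(C^2\)-small \(G\)-invariant normal field \(\varphi\), depending on \(\eps\) and on a real parameter \(s\), which is \(O(1)\) together with all its \(s\)-derivatives. Let \(S_\varphi\) be its graph. Orthogonal projection, made isometric by polar decomposition, identifies \(NS\) with \(NS_\varphi\), and hence identifies the two systems of tubular coordinates. Cutting off this identification on \(\{4r_0\leq r\leq5r_0\}\) gives an equivariant diffeomorphism of \(\R^n\). We use it to pull objects constructed from \(S_\varphi\) back to \(M_\eps\). The estimates above and in the next lemma hold for \(S_\varphi\) in place of \(S\), with \(\partial_s\) among the permitted derivatives.

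\begin{lem}\label{lem:parametrix}
Let \(e=O(\eps^{j-}\rho^{-2}w^2)\) be an invariant symmetric \(2\)-tensor. There are an invariant tensor \(h=O(\eps^{j-}w)\) and an invariant normal field \(\lambda=O(\eps^{j-})\) such that, for the metric \(b\),
\[
\tfrac12\Delta_Lh+e=\eps^{-2}\tZ_\lambda+O(\eps^{(j+1)-}\rho^{-2}w^2).
\]
\end{lem}
\begin{proof}
Solve \(\frac12\nabla^*\nabla u=-\psi e\) for the flat metric, by applying the Newton potential of \(\R^n\) to the outer components. Extend \(\rho\) by \(\eps\) to \(\{r<\eps\}\). Since \(q\geq3\), the integral of \(\rho^{-2}\) over a ball of radius \(t\leq1\) is at most \(C\min(t^{n-2},\eps^{-2}t^n)\). At infinity \(\rho^{-2}w^2\) decays faster than \(|x|^{-n}\). Summing over dyadic annuli, we lose only a logarithm and get \(|u|\leq C\eps^{j-}w\). Schauder estimates on balls of radius \(c\rho\) control the derivatives \(\rho\,\partial_x\). Each remaining derivative is a smooth compactly supported vector field plus a parameter derivative. Its commutator with the Laplacian is a second order operator with smooth bounded coefficients, so it is controlled by induction. Thus \(u=O(\eps^{j-}w)\).

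The tensor \(e_1=e+\frac12\Delta_L(\psi u)\) is supported in the tube. Since \(b-\eta=O(R^{-1})\) for \(R\geq2\), we have \(\eps^2e_1=O(\eps^{j-}R^{-3})\). Define \(\lambda\) by \(\lambda\cdot v=\int_F\langle\eps^2e_1,Z_v\rangle\). By Proposition \ref{prop:kernel}, on each fibre there is a unique decaying solution \(u_1\perp\tZ_v\) of
\[
\tfrac12\alpha^{-2}L_Fu_1=\tZ_\lambda-\eps^2e_1 .
\]
The solution operator commutes with \(\nabla^S\) and with parameter derivatives. Hence \(u_1=O(\eps^{j-}R^{-\mu})\) for every \(\mu<1\), and so \(u_1=O(\eps^{j-}R^{-1})\) in the tube. By \eqref{eq:model}, the tensor \(h=\psi u+\zeta u_1\) has the required property.
\end{proof}

Fix a large integer \(K\). By \eqref{eq:identities}, the map
\[
h\mapsto\Ric(b+h)+\delta^*_{b+h}B_bh
\]
is \(\Ric(b)+\frac12\Delta_Lh\) plus terms of quadratic order. Starting from Lemma \ref{lem:force}, each application of Lemma \ref{lem:parametrix} improves the error by a factor \(\eps^{1-}\). For any admissible family, \(K\) applications give a tensor \(h=O(\eps^{1-}w)\) and a normal field \(\lambda(\varphi)\). If \(b_\varphi\) denotes the first approximation for \(S_\varphi\), then \(g=b_\varphi+h\) and \(W=B_{b_\varphi}h\) satisfy
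\begin{equation}\label{eq:family}
\Ric(g)+\delta_g^*W=\eps^{-2}\tZ_{\lambda(\varphi)}+O(\eps^K\rho^{-2}w^2).
\end{equation}
The result depends only on the values of \(\eps\) and \(\varphi\). Applying \(\Pi\) and using Lemmas \ref{lem:projection} and \ref{lem:force}, we find
\begin{equation}\label{eq:lambda}
\eps^{-1}\lambda(\varphi)=\mathcal B(S_\varphi)+O(\eps^{1-}).
\end{equation}

We now use the hypotheses on \(S\). We have \(\mathcal B(S)=0\), and the linearization \(J\) of \(\varphi\mapsto\mathcal B(S_\varphi)\) is the Jacobi operator of \eqref{eq:action} multiplied by a nowhere vanishing function. Hence \(J\) is invertible on smooth invariant normal fields.

\begin{prop}\label{prop:approximate}
There is an invariant normal field \(\varphi_\eps=O(\eps^{1-})\) with \(\lambda(\varphi_\eps)=O(\eps^K)\). The corresponding metric \(g_\eps=b+O(\eps^{1-}w)\) and one-form \(W_\eps=O(\rho^{-1}w)\) satisfy
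\begin{equation}\label{eq:approximate}
\Ric(g_\eps)+\delta^*W_\eps=O(\eps^K\rho^{-2}w^2).
\end{equation}
\end{prop}
\begin{proof}
Write \(\eps^{-1}\lambda(\varphi)=J\varphi+\mathcal R(\varphi)\), so that \(\mathcal R(0)=O(\eps^{1-})\). Suppose that \(\varphi=O(\eps^{1-})\) and \(\varphi'-\varphi=O(\eps^{j-})\) with \(j\geq1\). We claim that
\[
\mathcal R(\varphi')-\mathcal R(\varphi)=O(\eps^{(j+1)-}).
\]
This is clear for the term \(\mathcal B(S_\varphi)-J\varphi\). For the error term in \eqref{eq:lambda}, take \(j'<j\), use the admissible family \(\varphi+s\eps^{-j'}(\varphi'-\varphi)\), and integrate the \(s\)-derivative from \(0\) to \(\eps^{j'}\). This proves the claim. Finitely many iterations of \(\varphi\mapsto-J^{-1}\mathcal R(\varphi)\), starting at \(0\), now give \(\varphi_\eps\).
\end{proof}

\section{Invertibility of the linearized operator}\label{sec:linear}

The aim of this section is Proposition \ref{prop:inverse}, which bounds the inverse of the Lichnerowicz Laplacian of \(g_\eps\), for suitable \(\eps\), by a power of \(\eps\) which does not depend on \(K\). Constants appearing in exponents of \(\eps\) are independent of \(K\) unless we say otherwise. Other constants may depend on \(K\).

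Let \(|h|\) be the Hermitian norm of the inner components in the tube and of the outer components elsewhere. The volume density of \(g_\eps\) is invariant, hence real, and we put \(d\mu=\eps^{1-q}dv_{g_\eps}\). Define
\[
\|h\|_j^2=\sum_{i\leq j}\int_{M_\eps}\rho^{2i-2}|\nabla^ih|^2\,d\mu,\qquad \|h\|=\|h\|_1 .
\]
Let \(\Hil\) be the real Hilbert space of invariant symmetric \(2\)-tensors, or one-forms, with \(\|h\|<\infty\). On the tube, \(\|h\|^2\) is uniformly equivalent to
\[
\int_S\int_F[h]^2,\qquad [h]=|\nabla^Fh|+\eps|\nabla^Sh|+R^{-1}|h| .
\]
A tensor which is \(O(w)\) has \(\|h\|_j\leq C\eps^{1-q/2}\).

Let \(\Delta\) be \(\Delta_L\) on \(2\)-tensors and \(\nabla^*\nabla\) on one-forms. In inner or outer components it is a small perturbation of a Riemannian Laplacian. On rescaled balls of radius \(c\rho\), with the \(\tau\)-circle unwrapped where it is short, the usual local estimates are uniform in \(\eps\). They give
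\begin{equation}\label{eq:elliptic}
\begin{gathered}
\|h\|_{j+2}\leq C\big(\|\rho^2\Delta h\|_j+\|h\|_0\big),\\
\sup\,(1+|x|)^{n/2-1}|h|\leq C\eps^{-m/2}\|h\|_n .
\end{gathered}
\end{equation}

The form \(Q(h,k)=\int g_\eps(\Delta h,k)\,d\mu\) extends to a real, symmetric and uniformly bounded form on \(\Hil\). By \eqref{eq:connection}, on the tube it is \(Q^F+Q^S+Q^{\mathrm{err}}\), where
\[
Q^F(h,k)=\int_S\alpha^{q-1}\int_F\langle L_Fh,k\rangle,\qquad
Q^S(h,k)=\eps^2\int_S\alpha^{q+1}\int_F\langle\nabla^Sh,\nabla^Sk\rangle,
\]
\begin{equation}\label{eq:error}
|Q^{\mathrm{err}}(h,k)|\leq C\int_S\int_F(r+\eps^{1-})\,[h]\,[k].
\end{equation}
Here \(S\) has the measure of \(\gamma\), the pairings are complex bilinear, and \(L_F\) is replaced by \(\nabla^*\nabla\) for one-forms.

\begin{lem}\label{lem:concentration}
Along a sequence \(\eps\to0\), let \(h\in\Hil\) be bounded. Suppose that for every \(r_1>0\) we have \(Q(h,k)=o(1)\|k\|\) uniformly for \(k\) supported in \(\{r\geq r_1\}\). Then there are \(r_\eps\geq\sqrt\eps\) with \(r_\eps\to0\) such that \(\|h-\chi(r/r_\eps)h\|\to0\).
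\end{lem}
\begin{proof}
Let \(u_\eps\) be the outer components of \(\eps^{1-q/2}h\). On \(\{r\geq r_1\}\), the form \(Q\) is a constant multiple of the Euclidean Dirichlet form of such rescaled components, up to an error \(o(1)\) in norm. A weak subsequential limit \(u\) of \(u_\eps\) is therefore harmonic on \(\R^n\setminus S\), and \(\int|\partial u|^2+\rho^{-2}|u|^2<\infty\). Let \(\phi\) be cutoff functions vanishing near \(S\) and near infinity, with \(|\partial\phi|\leq C/\rho\) and \(\phi\to1\). Then
\[
\int\phi^2|\partial u|^2\leq4\int|\partial\phi|^2|u|^2\to0,
\]
so \(u=0\). By Rellich's theorem \(u_\eps\to0\) in \(L^2_{\mathrm{loc}}(\R^n\setminus S)\).

Now let \(\phi=1-\chi(r/r_1)\), and test with the tensor obtained from \(\phi^2h\) by conjugating the outer components. This gives \(\int|\partial(\phi u_\eps)|^2\to0\), and hence \(\|\phi h\|\to0\) by Hardy's inequality. Finally let \(r_1\) tend to zero slowly.
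\end{proof}

\begin{lem}\label{lem:oneforms}
Let \(g\) be invariant metrics with \(\sup\rho^j|\nabla^j(g-g_\eps)|\to0\) for \(j\leq2\). For small \(\eps\), the operators \(\nabla^*\nabla\) and \(\nabla^*\nabla-\Ric\) of \(g\) on one-forms map \(\Hil\) isomorphically to its dual, with uniformly bounded inverses.
\end{lem}
\begin{proof}
Since \(\sup\rho^2|\Ric(g)|\to0\), the bilinear forms of these operators differ from \(Q\) by \(o(1)\). As \(Q\) is symmetric, it is enough to exclude a sequence with \(\|h\|=1\) and \(Q(h,\cdot)\to0\). Given such a sequence, let \(h'=\chi(r/r_\eps)h\) as in Lemma \ref{lem:concentration}, and let \(\bar h'\in\Hil\) have the conjugate inner components. By \eqref{eq:error} and Hardy's inequality on \(F\) we get \(Q(h,\bar h')\geq c-o(1)\), a contradiction.
\end{proof}

Applying \(B\) to \eqref{eq:approximate} gives \((\nabla^*\nabla-\Ric)W_\eps=O(\eps^K\rho^{-3}w^2)\). By Lemma \ref{lem:oneforms} and \eqref{eq:elliptic}, and since \(n\geq4\), it follows that \(\rho|W_\eps|\leq C\eps^{K-C}\). Interpolation with the bound \(W_\eps=O(\rho^{-1})\) controls all derivatives, so
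\begin{equation}\label{eq:negligible}
W_\eps=O(\eps^{K-C}\rho^{-1}),\qquad \Ric(g_\eps)=O(\eps^{K-C}\rho^{-2}).
\end{equation}

In the rest of the section \(\Hil\) consists of \(2\)-tensors, and \(K\) is large. We decompose \(h\in\Hil\) as
\begin{equation}\label{eq:decomposition}
h=\zeta Z_f+\zeta a+h^\perp,\qquad f\cdot v=\int_F\langle h,\tZ_v\rangle,\qquad a=P_\Neg(\zeta h).
\end{equation}
Here \(f\) is a normal field and \(a\) is a section of the bundle over \(S\) with fibre \(\Neg\). Both are \(G\)-invariant. Both are real, because \(\tZ_v\) and \(\Neg\) are even. For sections over \(S\), the symbol \(\|\cdot\|\) denotes the \(L^2\) norm.

We call \(h\) \emph{almost null} if \(|Q(h,k)|\leq C\eps^{n+1}\|h\|\|k\|\) for all \(k\in\Hil\), with a fixed constant \(C\). We will show that an almost null tensor is dominated by its component \(a\). The nondegeneracy of \(S\) controls the low frequencies of \(f\).

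\begin{lem}\label{lem:lowfrequency}
There is \(\sigma\in(0,1/4]\), depending on \(K\), such that every almost null \(h\) satisfies
\[
\|f\|\leq C\eps^\sigma\|\nabla f\|+C\eps^{1/4}\|h\| .
\]
\end{lem}
\begin{proof}
Let \(\dot\varphi\) be a smooth invariant normal field. We differentiate \eqref{eq:family} and \eqref{eq:lambda} along the admissible family \(\varphi_\eps+s\dot\varphi\) at \(s=0\). We have \(\dot g=O(w)\). The one-form \(\beta=\dot W-B_{g_\eps}\dot g\) is \(O(\rho^{-1}w^2)\), since \(\dot W=B_\eta\dot g\) near infinity. With \eqref{eq:identities} and \eqref{eq:negligible} we get
\[
\tfrac12\Delta_L\dot g+\delta^*\beta=\eps^{-1}(\tZ_{J\dot\varphi}+e)+O(\eps^{K-C}\rho^{-2}w),
\]
where \(e=O(\eps^{1-})\) is supported where \(R\) is bounded.

Solve \(\nabla^*\nabla\Xi=2\beta\) by Lemma \ref{lem:oneforms}, and put \(k=(\dot g+\delta^*\Xi)/(2\eps)\). By \eqref{eq:elliptic} we have \(\|k\|\leq C\eps^{-1-q/2}\leq C\eps^{-n}\). The last identity in \eqref{eq:identities} and \eqref{eq:negligible} show that \(\Delta_Lk=\eps^{-2}(\tZ_{J\dot\varphi}+e)\), up to an error of size \(\eps^{K-C}\) in the dual of \(\Hil\). Therefore
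\[
\Big|Q(h,k)-\int_S\alpha^{q+1}f\cdot J\dot\varphi\Big|\leq C\eps^{1/2}\|h\| .
\]
If \(h\) is almost null, it follows that \(|\int\alpha^{q+1}f\cdot J\dot\varphi|\leq C(\dot\varphi)\,\eps^{1/2}\|h\|\).

Since \(J\) is surjective on smooth invariant fields, the family of all distributions \(\eps^{-1/2}f/\|h\|\) arising in this way is bounded on each smooth test field. By the Banach--Steinhaus theorem it is bounded in \(H^{-j}(S)\) for some \(j\geq1\). Now use the interpolation inequality
\[
\|f\|\leq t\|\nabla f\|+Ct^{-j}\|f\|_{H^{-j}}
\]
with \(t=\eps^\sigma\) and \(\sigma=1/(4j)\).
\end{proof}

To differentiate \(Q\) with respect to \(\eps\) we must identify the spaces \(\Hil\). Consider the derivation which is \(\eps\partial_\eps\) on inner components for \(r\leq3r_0\), is \(\eps\partial_\eps\) on outer components for \(r\geq4r_0\), and is a convex combination of the two in between. Its parallel transport identifies the spaces for \(\eps\in[\eps_0,2\eps_0]\), with bounds independent of \(\eps_0\). Then \(Q\) is a \(C^1\) family of forms, and \(\dot Q=\eps\partial_\eps Q\) is uniformly bounded. On \(\{r\leq3r_0\}\) we have \(\dot Q=2Q^S+\dot Q^{\mathrm{err}}\), and \(\dot Q^{\mathrm{err}}\) also satisfies \eqref{eq:error}.

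Put
\[
\langle f\rangle=\eps\|\nabla f\|+\eps^{1-\sigma}\|f\|,\qquad \langle a\rangle=\eps\|\nabla a\|+\|a\| .
\]
Since \(Z_v\in L^2(F)\), we have \(|Q^S(\zeta Z_f,k)|\leq C\langle f\rangle\|k\|\).

\begin{lem}\label{lem:translations}
Let \(\mathcal E\) be either \(Q-Q^S\) or \(\dot Q-2Q^S\). Then, as \(\eps\to0\),
\[
|\mathcal E(\zeta Z_f,k)|\leq o(1)\langle f\rangle\|k\|,\qquad
|\mathcal E(\zeta Z_f,\zeta Z_f)|\leq o(1)\langle f\rangle^2 .
\]
\end{lem}
\begin{proof}
Since \(L_FZ_v=0\), we have \(|Q^F(\zeta Z_f,k)|\leq C\eps\|f\|\|k\|\). Since \(\|R\zeta Z_v\|_{L^2(F)}\leq C\eps^{-1/2}\), the right hand side of \eqref{eq:error} is at most \(C(\eps^{1-}\|f\|+\eps^{(3/2)-}\|\nabla f\|)\|k\|\). This proves the first estimate.

For the second, integration over the fibres gives
\begin{multline*}
(Q-Q^S)(\zeta Z_f,\zeta Z_{f'})\\
=\int_Sc_0f\cdot f'+c_1(f,\nabla f')+c_1(f',\nabla f)+c_2(\nabla f,\nabla f'),
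\end{multline*}
where \(c_1=O(\eps^{2-})\) and \(c_2=O(\eps^{3-})\) by \eqref{eq:error}. The point is that also \(c_0=O(\eps^{2-})\). To see this, let \(f\) be a fixed smooth local section of \(NS\). By \eqref{eq:model} we have \(\Delta_LZ_f=O(\eps^{0-}r^{-1}R^{1-q})\). Integrating by parts in the formula above, and replacing \(g_\eps\) by \(g^0\) in the pairing and in the measure, we find
\[
c_0f=\alpha^{q+1}\Pi(\Delta_LZ_f)+O(\eps^{2-}).
\]
Let \(\Xi\) be the one-form with inner components \(\eps\alpha\,d^F\hat z_f\). By \eqref{eq:connection},
\[
u=\delta^*\Xi-Z_f=O(\eps^{1-}),\qquad \beta=\nabla^*\nabla\Xi=O(\eps^{1-}r^{-1}).
\]
By \eqref{eq:identities} and \eqref{eq:negligible} we have \(\Delta_LZ_f=\delta^*\beta-\Delta_Lu+O(\eps^{K-C})\). Lemma \ref{lem:projection} now gives \(\Pi(\Delta_LZ_f)=O(\eps^{2-})\), as required.

The bounds on \(c_0,c_1,c_2\) imply the second estimate for \(Q-Q^S\). They also hold for \(\eps\partial_\eps c_i\). The derivative of \(\zeta\) contributes terms with \((\eps\partial_\eps\zeta)Z_f\), which has norm \(o(1)\langle f\rangle\), and these are covered by the first estimate. This proves the second estimate for \(\dot Q-2Q^S\).
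\end{proof}

\begin{prop}\label{prop:almostnull}
There is \(c>0\) such that for small \(\eps\) every nonzero almost null tensor \(h\) satisfies
\[
a\neq0,\qquad c\,\eps\|\nabla a\|\leq\|a\|,\qquad \dot Q(h,h)\geq c\,\eps^2\|h\|^2 .
\]
\end{prop}
\begin{proof}
It is enough to consider an arbitrary sequence of almost null tensors with \(\eps\to0\), normalized by
\[
\eps\|\nabla f\|+\langle a\rangle+\|h^\perp\|=1 .
\]

\stepheader{Step 1: Localization}
We have \(\|h\|\leq C(1+\|f\|)\). Lemma \ref{lem:lowfrequency} then gives
\begin{equation}\label{eq:fbound}
\langle f\rangle\leq C\eps\|\nabla f\|+o(1),\qquad \|h\|\leq C/\eps .
\end{equation}
Hence \(Q(h,k)\to0\) whenever \(\|k\|\leq C/\eps\). On each set \(\{r\geq r_1\}\) the norm of \(\zeta Z_f+\zeta a\) tends to zero, by the decay of \(Z_v\) and \(\Neg\). So Lemma \ref{lem:concentration} applies to \(h^\perp\), and \(h'=\chi(r/r_\eps)h^\perp\) satisfies \(\|h^\perp-h'\|\to0\).

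On every fibre \(h'\) is orthogonal to the \(\tZ_v\). Moreover
\[
P_\Neg(\zeta h^\perp)=P_\Neg\big((1-\zeta^2)(Z_f+a)\big)
\]
is exponentially small, so \(\langle P_\Neg h'\rangle\to0\).

\stepheader{Step 2: The components \(f\) and \(h^\perp\) are small}
Test with \(k=\zeta Z_f+\bar h'\), where the bar conjugates inner components. By Lemma \ref{lem:translations}, we may replace \(Q\) by \(Q^S\) in all terms containing \(Z_f\). By \eqref{eq:error}, we may replace it by \(Q^F+Q^S\) in the others. The terms containing \(a\) tend to zero, because \(P_\Neg\) commutes with \(L_F\) and \(\nabla^S\), annihilates \(Z_f\), and is small on \(h'\). What remains is
\[
Q^F(h',\bar h')+Q^S(\bar k,k)\to0 .
\]
By \eqref{eq:coercive} this implies
\[
\int_S\int_F|\nabla^Fh'|^2+R^{-2}|h'|^2+\eps^2|\nabla^Sk|^2\to0 .
\]
Pairing \(\nabla^Sk\) with \(\tZ_v\) gives \(\nabla f\cdot v\), so \(\eps\|\nabla f\|\to0\). It follows that \(\|h'\|\to0\). With \eqref{eq:fbound} we conclude that
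\[
\langle f\rangle\to0,\qquad \|h^\perp\|\to0,\qquad \langle a\rangle\to1 .
\]

\stepheader{Step 3: The component \(a\) oscillates}
Testing with \(\zeta a\) now gives
\[
\int_S\alpha^{q-1}\langle L_Fa,a\rangle_{L^2(F)}+\eps^2\alpha^{q+1}|\nabla a|^2\to0 .
\]
Since \(L_F\) is negative definite on \(\Neg\), both \(\|a\|\) and \(\eps\|\nabla a\|\) are eventually bounded below by a positive constant which depends only on \(S\) and \(\xi\). Finally, Lemma \ref{lem:translations} and Step 2 give
\[
\dot Q(h,h)=2\eps^2\int_S\alpha^{q+1}|\nabla a|^2+o(1)\geq c .
\]
Since \(\|h\|\leq C/\eps\), the proposition follows.
\end{proof}

\begin{prop}\label{prop:inverse}
For every small \(\eps_0\) there is \(\eps\in[\eps_0,2\eps_0]\) such that \(\Delta_L\) maps \(\Hil\) isomorphically to its dual, and
\[
\|h\|_{j+2}\leq C_j\,\eps^{-5(n+1)}\|\rho^2\Delta_Lh\|_j\qquad\text{for all }j\geq0 .
\]
\end{prop}
\begin{proof}
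Let \(T_s\) be the self-adjoint operator which represents the form \(Q\) for \(\eps=s\eps_0\), with respect to the inner product for \(\eps_0\). Put \(\Lambda=\eps_0^{-n-1}\). The spectral subspace for \([-1/\Lambda,1/\Lambda]\) consists of almost null tensors. By Proposition \ref{prop:almostnull}, the map \(h\mapsto a\) embeds it in a space of sections satisfying \(\|\nabla a\|\leq C\eps^{-1}\|a\|\). By Weyl's law its dimension is at most \(C\eps^{-m}\leq\Lambda\). The same proposition gives \(\langle T_s'h,h\rangle\geq\|h\|^2/\Lambda\) on this subspace. Now apply Lemma \ref{lem:selection} and \eqref{eq:elliptic}.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

In this section we correct \(g_\eps\) to a Ricci flat metric and return to real time. Combining the result with Section \ref{sec:balanced} proves Theorem \ref{thm:main}.

\begin{proof}[Proof of Theorem \ref{thm:gluing}]
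Let \(K\) be large, and let \(\eps\) be a small value given by Proposition \ref{prop:inverse}.

\stepheader{Step 1: An exact solution}
For invariant \(h\) put
\[
\mathcal P(h)=\Ric(g_\eps+h)+\delta^*_{g_\eps+h}(W_\eps+B_{g_\eps}h).
\]
We measure \(h\) by \(\|h\|_{2n+2}\) and \(\mathcal P(h)\) by \(\|\rho^2\mathcal P(h)\|_{2n}\). By \eqref{eq:approximate} and \eqref{eq:negligible}, both \(\mathcal P(0)\) and \(\mathcal P'(0)-\frac12\Delta_L\) have norm at most \(C\eps^{K-C}\). By \eqref{eq:elliptic}, the second derivative of \(\mathcal P\) is at most \(C\eps^{-m/2}\) on the ball of radius \(\eps^m\). If \(K\) is large enough, Proposition \ref{prop:inverse} and the contraction principle give a solution of \(\mathcal P(h)=0\) with norm at most \(\eps^{K/2}\). The metric \(g=g_\eps+h\) is smooth by elliptic regularity.

By \eqref{eq:identities}, the one-form \(W=W_\eps+B_{g_\eps}h\) satisfies \((\nabla^*\nabla-\Ric)W=0\) for the metric \(g\). Lemma \ref{lem:oneforms} gives \(W=0\), so \(\Ric(g)=0\).

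Near infinity, the equation \(\mathcal P(h)=0\) says that the Euclidean Laplacian of the outer components of \(g-\eta\) is of quadratic order in \(g-\eta\) and its derivatives. By \eqref{eq:elliptic} we have \(g-\eta=O(|x|^{1-n/2})\). Using the equation twice improves this to \(O(|x|^{2-n})\), with corresponding decay of derivatives.

\stepheader{Step 2: The Lorentzian metric}
Let \(\Omega=\{r>\eps\}\subset\R^n\), with boundary \(\Sigma\cong UNS\). Since \(g\) is invariant, over \(\Omega\) it has the form \(u\,d\tau^2+2i\,d\tau\,\beta+\bar g\), where \(u\), \(\beta\) and \(\bar g\) are real and independent of \(\tau\). The real metric
\[
\mathbf g=-u\,dt^2+2\,dt\,\beta+\bar g
\]
on \(\R\times\Omega\) arises from \(g\) by the substitution \(t=i\tau\), so it is Ricci flat. It has the complete Killing fields \(\partial_t\) and \(\xi\).

For \(g^0\) we have \(u=\alpha^2V\) and \(\bar g\geq|dy|^2+\alpha^2(V^{-1}dr^2+r^2|D\nu|^2)\). The inner components of \(g\) are close to those of \(g^0\) in the tube, and its outer components are close to those of \(\eta\) elsewhere. Hence \(\bar g\) is positive definite and \(\mathbf g\) is Lorentzian. For the same reason \(\partial_t\) is timelike in the tube, and \(\partial_t-\xi\) is timelike outside it. In the non-rotating coordinates \((t,e^{tA}x)\) the latter field is the time translation, and Step 1 gives property (b).

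\stepheader{Step 3: The horizon}
Let \(\kappa=(q-2)/(2\eps)\) and \(\varrho=\sqrt{R-1}\). Near \(\Sigma\) the manifold \(M_\eps\) is a disc times \(\Sigma\), with coordinates \(v_\pm=\varrho e^{\pm i\kappa\tau}\) on the disc. Like every smooth rotation invariant symmetric \(2\)-tensor, \(g\) has the form
\[
c\,dv_+dv_-+\sum_\pm\big(c_\pm\,(v_\mp dv_\pm)^2+v_\mp dv_\pm\,\beta_\pm\big)+g_\Sigma .
\]
Here \(c\) and \(c_\pm\) are functions, \(\beta_\pm\) are one-forms, and \(g_\Sigma\) is a \(2\)-tensor on \(\Sigma\), all depending smoothly on \(v_+v_-\geq0\). By invariance they are real, and \(c\) and \(g_\Sigma\) are positive for \(v_+v_-=0\).

The metric \(\mathbf g\) is given by the same expression in the real coordinates \(v_\pm=\varrho e^{\pm\kappa t}\). Extending the coefficients to small negative values of \(v_+v_-\) extends \(\mathbf g\) smoothly across \(\{v_+v_-=0\}\). This set is a bifurcate Killing horizon for \(\partial_t=\kappa(v_+\partial_{v_+}-v_-\partial_{v_-})\), with bifurcation surface \(\Sigma\). This proves (d). The slice \(\{t=0\}\) continues through \(\Sigma\) as the smooth spacelike hypersurface \(\{v_+=v_-\}\).

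\stepheader{Step 4: Causality}
The slices are spacelike, so causal curves can be parametrized by \(t\). Along \(\{v_+=v_-\}\) near \(\Sigma\), causal vectors satisfy \(|d(v_++v_-)|\leq C|d(v_+-v_-)|\) by compactness. This means that \(|d\log\varrho|\leq C\kappa|dt|\), and by time translation the same holds for all \(t\). Near infinity they satisfy \(|d|x||\leq2|dt|\). On a bounded interval of \(t\), a causal curve therefore stays in a compact set and has bounded speed. So every inextendible causal curve meets every slice, which proves (a).

The boundary of the chronological future of the end is achronal, and it is invariant under the flows of \(\partial_t\) and \(\partial_t-\xi\). At every point one of these fields has a timelike orbit, so the boundary is empty. Since \(\Omega\) is connected, the future of the end is all of \(\R\times\Omega\). The same argument applies to the past, and (c) follows.
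\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:minimal} and Lemma \ref{lem:balanced}, for all sufficiently large \(n\) there is a balanced submanifold \(S\subset\R^n\), diffeomorphic to \(X\times Y\), which satisfies the hypotheses of Theorem \ref{thm:gluing}. That theorem gives a stationary vacuum black hole with horizon \(UNS\).

Spheres and Stiefel manifolds are stably parallelizable, so the normal bundle of \(S\) is stably trivial. It is trivial as soon as its rank \(q\) exceeds \(\dim S\). The horizon is then diffeomorphic to \(X\times Y\times S^{q-1}\).
\end{proof}

\end{document}
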